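# Snowflakes of Doubling Euclidean Sets: Near-Isometric Embeddings in Optimal Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Johnson–Lindenstrauss lemma represents $n$ Euclidean points in $O(\varepsilon^{-2}\log n)$ dimensions with distortion $1+\varepsilon$. It is natural to ask whether $\log n$ can be replaced by the doubling dimension $d$ of the set. This is now known to be impossible for the original distances. For the snowflaked distances $\|y-z\|^\alpha$, $0<\alpha<1$, Gottlieb and Krauthgamer obtained dimension $\tilde O(\varepsilon^{-4}d^2)$, and Bartal, Recht and Schulman obtained $\tilde O(\varepsilon^{-3}d)$. We prove that $O_\alpha(\varepsilon^{-2}d)$ dimensions suffice, with no logarithmic factor in either $d$ or $1/\varepsilon$. For fixed $\alpha$, this is optimal in the worst case unless $\varepsilon$ is exponentially small in $d$. The proof starts from Gaussian matrices that are accurate at most locations and repairs them elsewhere. Small errors are removed by averaged projections onto convex sets of matrices, and large errors by one additional block of coordinates.

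## I. Introduction

### A. Setup

Let $X$ be a subset of a real Hilbert space, which we wish to represent with few coordinates. If $X$ has $n$ points, the Johnson–Lindenstrauss (JL) lemma [1] preserves all distances within a factor $1+\varepsilon$ using $O(\varepsilon^{-2}\log n)$ coordinates. This is optimal in the worst case unless $\varepsilon$ is very small [2], [3].

Cardinality, however, is a poor measure of complexity for structured sets. A standard alternative is the *doubling dimension* $d=\log_2K$, where every ball of $X$ can be covered by $K$ balls of half the radius. One can always take $d\le\log_2 n$, and $d$ is finite for many infinite sets. There are two main formulations of dimension reduction in terms of $d$.

(a) *Original metric:* Find a map $\Psi:X\to\mathbb R^m$ that approximately preserves $\|y-z\|$.

(b) *Snowflaked metric:* Fix $\alpha\in(0,1)$ and find $\Psi:X\to\mathbb R^m$ such that
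$$\|y-z\|^\alpha\le\|\Psi(y)-\Psi(z)\|\le(1+\varepsilon)\|y-z\|^\alpha\qquad\text{for all }y,z\in X.\tag{1}$$

A map satisfying (1) still determines every distance up to a factor $(1+\varepsilon)^{1/\alpha}$. We are interested in the least $m$ that guarantees (1), as a function of $d$ and $\varepsilon$.

### B. Background

*1) Original Metric:* Lang and Plaut [4] and Gupta, Krauthgamer and Lee [5] asked whether (a) can be achieved with dimension and distortion depending only on $d$. A recent preprint [6] gives a counterexample. Indyk and Naor [7] showed that dimension $O(d)$ suffices for the weaker task of preserving an approximate nearest neighbor.

*2) Snowflaked Metric:* The available results depend on whether the input is Euclidean.

*General metric spaces:* By Assouad's theorem [8], every snowflake of a doubling metric space has a bi-Lipschitz embedding in a finite-dimensional Euclidean space. Naor and Neiman [9] achieved dimension $O(d)$ for $\alpha>1/2$. See [10], [11] for recent work, including the regime $\alpha\to1$. In these results the distortion grows with $d$ when $\alpha$ is fixed.

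*Euclidean sets:* Here the distortion can approach one. Kahane [12] and Talagrand [13] proved this for the real line. For arbitrary doubling sets and fixed $\alpha$, Gottlieb and Krauthgamer [14] established (1) with $m=\tilde O(\varepsilon^{-4}d^2)$, where $\tilde O$ hides powers of $\log(d/\varepsilon)$. The best bound we know of in the literature is due to Bartal, Recht and Schulman [15]:
$$m=\tilde O(\varepsilon^{-3}d).\tag{2}$$
This leaves open whether the JL bound itself holds with $d$ in place of $\log n$. Even for constant $\varepsilon$, (2) does not give dimension $O(d)$.

### C. Contribution

Theorem II.1 shows that (1) can always be achieved with
$$m\le C_\alpha\,\varepsilon^{-2}d.\tag{3}$$
There is no restriction on the relative sizes of $d$ and $1/\varepsilon$, or on the cardinality, aspect ratio or ambient dimension of $X$. Theorem II.2, a short consequence of the sketching bounds of Alon and Klartag [3], gives a matching lower bound for $\varepsilon\ge2^{-0.49d}$.

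### D. Approach

As in [8], [14], [15], we build one map per scale and add the results. As in [14], [15], each map approximates a Gaussian-kernel feature map.

In a unit neighborhood, the relevant features have Gaussian width $O(\sqrt d)$. Bounds going back to Gordon [16] then show that a Gaussian matrix with $O(\varepsilon^{-2}d)$ rows is accurate there, except with probability $e^{-\Omega(d)}$. The difficulty is to be accurate everywhere. A union bound over a neighborhood of radius $r$ costs a factor $\log r$ in the dimension, and gluing with padded partitions requires $r$ to grow with both $d$ and $1/\varepsilon$. We avoid these losses in three steps.

First, we let the matrix depend on the location. By Gaussian isoperimetry, a typical matrix is close in Frobenius norm to one that is accurate at any given nearby location. For small corrections the accuracy constraints can be linearized. Averaged convex projections then produce corrections that change by only $O(\varepsilon)$ between neighboring locations.

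Second, we treat the locations that need a large correction. They form sparse islands, in the sense of Gács [17] and of Durand, Romashchenko and Shen [18], whose counting argument we adapt to correlated Gaussian events. Around each island we switch to a fresh matrix. Although islands may be nested to any depth, two blocks of coordinates suffice.

Third, we make each scale nearly orthogonal to the sum of the coarser ones. All scales can then share the same coordinates.

## II. Result

### A. Setup

*1) Assumptions:* Throughout, $X$ is a subset of a real Hilbert space and $B(x,r):=\{y\in X:\|x-y\|\le r\}$ for $x\in X$. Every such ball is covered by at most $K\ge2$ such balls of radius $r/2$, and $d:=\log_2K$. We write $\|\cdot\|$ for the Euclidean norm of a vector and for the Frobenius norm of a matrix.

*2) Constants:* The exponent $\alpha\in(0,1)$ is fixed. The letters $C,c$ denote positive constants that depend only on $\alpha$ and may change from line to line.

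*3) Terminology:*

**Definition II.1 (Separated set).** A set is *$r$-separated* if distinct points of it are at distance at least $r$.

Iterating the doubling condition gives, for $\rho\ge r$,
$$|S|\le(4\rho/r)^d\quad\text{for every $r$-separated }S\subseteq B(x,\rho).\tag{4}$$
We use doubling only through (4), which is inherited by subsets and rescalings of $X$.

**Definition II.2 (Gaussian width).** For a bounded set $V\subset\mathbb R^n$ and a standard Gaussian vector $g$, let $\omega(V):=\mathbb E\sup_{v\in V}\langle g,v\rangle$. Also let $\operatorname{rad}(V):=\sup_{v\in V}\|v\|$.

### B. Results

**Theorem II.1 (Embedding).** *For every $\alpha\in(0,1)$ there is a constant $C_\alpha$ with the following property. For every $X$ as above and every $\varepsilon\in(0,1)$, there is a map $\Psi:X\to\mathbb R^m$ satisfying (1), with $m\le C_\alpha\varepsilon^{-2}d$.*

**Theorem II.2 (Lower bound).** *For every $\alpha\in(0,1)$ there are $c_\alpha,\varepsilon_\alpha>0$ with the following property. For every sufficiently large integer $K$ and every $\varepsilon\in[K^{-0.49},\varepsilon_\alpha]$, there is a Euclidean set $X$ with doubling constant at most $K$ for which (1) requires $m\ge c_\alpha\varepsilon^{-2}\log_2K$.*

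### C. Remarks

*1) Embedding:*

*Comparison to earlier bounds:* Theorem II.1 removes a factor $1/\varepsilon$ and all logarithms from (2). For $X=\mathbb R^D$, it embeds the snowflake of the whole space in $O_\alpha(D/\varepsilon^2)$ dimensions.

*General metrics:* Suppose that $\rho$ is a doubling metric and that $\rho^{1/\alpha}$ is Hilbertian for some $\alpha<1$. Applying the theorem to $\rho^{1/\alpha}$ embeds $\rho$ itself with distortion $1+\varepsilon$ in dimension (3). The theorem also covers the $\theta$-snowflake of a doubling subset of $L_p$, for $1\le p\le2$ and $\theta<p/2$, because $\|y-z\|_p^{p/2}$ is Hilbertian [19].

*Dependence on $\alpha$:* We have not optimized $C_\alpha$. It cannot remain bounded as $\alpha\to1$, since a limit of the embeddings would contradict [6].

*2) Lower bound:*

*Constant distortion:* For fixed $\varepsilon$, the order $d$ is necessary for every set, when $K$ is its least doubling constant. Indeed, (1) maps an $r/2$-separated subset of $B(x,r)$ to an $(r/2)^\alpha$-separated subset of a ball of radius $2r^\alpha$. Comparing volumes gives $K\le9^m$.

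*Tightness:* We do not claim that (3) is optimal for $\varepsilon<K^{-0.49}$.

## III. Proof Outline

This section proves Theorem II.1 from two lemmas on repairing Gaussian matrices. Those lemmas and Theorem II.2 are proved in full in the Appendix.

We may assume that $X$ is finite. Indeed, fix $x_0\in X$ and normalize the embeddings of finite sets containing $x_0$ by $\Psi(x_0)=0$. Each value $\Psi(y)$ then lies in a fixed compact ball of $\mathbb R^m$, and Tychonoff's theorem gives a limiting map that satisfies (1). We also assume $\varepsilon\le1/2$.

For a pair $y\ne z$ and a map $g$, we write $s:=\|y-z\|$ and $\Delta g:=g(y)-g(z)$.

### A. Reduction to a Single Scale

Define
$$k(s):=\int_1^2\lambda^{2\alpha-1}e^{-s^2/\lambda^2}\,d\lambda,\qquad\psi(s):=2\big(k(0)-k(s)\big).$$

**Lemma III.1 (Features).** *Let $n=|X|$. There is $\Phi:X\to\mathbb R^n$ such that $\|\Delta\Phi\|^2=\psi(s)$ and*
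$$\|\Phi(y)\|\le2,\qquad\|\Delta\Phi\|\le2\min(s,1),\qquad|\langle\Phi(y),\Phi(z)\rangle|\le\tfrac32e^{-s^2/4}.\tag{5}$$
*Moreover, for some $\kappa=\kappa(\alpha)>0$,*
$$\sum_{i\in\mathbb Z}4^{\alpha i}\psi(2^{-i}s)=\kappa s^{2\alpha}.\tag{6}$$

*Proof.* Gaussian kernels are positive definite on Hilbert space [19]. Hence there is $\Phi$ with $\langle\Phi(y),\Phi(z)\rangle=k(\|y-z\|)$. The bounds follow from $0\le k(s)\le\frac32e^{-s^2/4}$ and $\psi(s)\le2s^2$. The sum in (6) equals the convergent integral $2\int_0^\infty\lambda^{2\alpha-1}(1-e^{-s^2/\lambda^2})\,d\lambda$, which is homogeneous of degree $2\alpha$ in $s$. ∎

Set $\beta:=(1+\alpha)/2$ and $\gamma:=\alpha/2$. Errors will be measured against
$$\mu(s):=\begin{cases}s^\beta,&s\le1,\\ s^\gamma,&s\ge1,\end{cases}\qquad\nu(s):=\begin{cases}s^\alpha,&s\le1,\\ s^{5\alpha/4},&s\ge1.\end{cases}$$
In the next statement, $F$ represents the coarser scales that have already been constructed.

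**Proposition III.1 (Single scale).** *There is $C_0=C_0(\alpha)$ such that the following holds for $N\ge C_0\varepsilon^{-2}d$. Let $F:X\to\mathbb R^{2N}$ satisfy $\|\Delta F\|\le\min(s^\beta,s^\alpha)$ for all pairs. Then there is $f:X\to\mathbb R^{2N}$ such that, for all pairs,*
$$\|\Delta f\|\le C\min(s^\beta,1),\tag{7}$$
$$\big|\|\Delta f\|^2-\psi(s)\big|\le C\varepsilon\mu(s)^2,\tag{8}$$
$$|\langle\Delta f,\Delta F\rangle|\le C\varepsilon\mu(s)\nu(s).\tag{9}$$

*Proof of Theorem II.1.* Choose $L$ so that the terms with $|i|>L$ in (6) sum to at most $\varepsilon s^{2\alpha}$ for every distance $s$ in $X$. We construct $f_L,f_{L-1},\dots,f_{-L}$ in this order, and write $F_i:=\sum_{i<j\le L}2^{\alpha j}f_j$.

Suppose that each $f_j$ with $j>i$ satisfies (7) with $2^{-j}s$ in place of $s$. With $u_i:=2^{-i}s$, and since $0<\alpha<\beta$,
$$2^{-\alpha i}\|\Delta F_i\|\le C\sum_{l\ge1}2^{\alpha l}\min\big((2^{-l}u_i)^\beta,1\big)\le C_1\min(u_i^\beta,u_i^\alpha),$$
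where $C_1$ depends only on $\alpha$. Obtain $f_i$ by applying Proposition III.1 to $2^{-i}X$ and $F=2^{-\alpha i}F_i/C_1$. By (8) and (9),
$$\Big|\|\Delta F_{i-1}\|^2-\|\Delta F_i\|^2-4^{\alpha i}\psi(u_i)\Big|\le C\varepsilon s^{2\alpha}\,\frac{\mu(u_i)^2+\mu(u_i)\nu(u_i)}{u_i^{2\alpha}}.$$

The last fraction is at most $2u_i^{\beta-\alpha}$ for $u_i\le1$, and at most $2u_i^{-\alpha/4}$ for $u_i\ge1$. Its sum over $i$ is therefore at most $C$. Telescoping and using (6), we find
$$\big|\|\Delta F_{-L-1}\|^2-\kappa s^{2\alpha}\big|\le C\varepsilon s^{2\alpha}.$$
Replacing $\varepsilon$ by $c\varepsilon$ and rescaling gives (1) with $m=2N$. ∎

### B. Gaussian Matrices

Let $G\in\mathbb R^{N\times n}$ have independent centered Gaussian entries of variance $1/N$. For bounded sets $V\subset\mathbb R^n$ and $U\subset\mathbb R^N$ that contain $0$,
$$\mathbb E\sup_{v\in V}\big|\|Gv\|-\|v\|\big|\le\frac{C\,\omega(V)}{\sqrt N},\tag{10}$$
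$$\mathbb E\sup_{v\in V,\,w\in U}|\langle Gv,w\rangle|\le C\,\frac{\omega(V)\operatorname{rad}(U)+\omega(U)\operatorname{rad}(V)}{\sqrt N}.\tag{11}$$
Here (10) is the matrix deviation inequality [20], [21, Ch. 9], which for subsets of the sphere goes back to Gordon [16]. Inequality (11) is Chevet's [21, Ch. 8].

We also use Gaussian isoperimetry and concentration [22]. If $\mathbb P(G\in\mathcal A)\ge1/2$ and $\varphi$ is $\Lambda$-Lipschitz, then for $u>0$,
$$\mathbb P\big(\operatorname{dist}(G,\mathcal A)>u\big)\le e^{-Nu^2/2},\qquad\mathbb P\big(\varphi(G)\ge\mathbb E\varphi(G)+u\big)\le e^{-Nu^2/(2\Lambda^2)}.\tag{12}$$
Distances and Lipschitz constants refer to the Frobenius norm.

### C. Repairing the Defects

Fix $X$ and $F$ as in Proposition III.1. The constant $C_0$ is chosen last, and no constant $C$ or $c$ below depends on it. Set
$$W:=\varepsilon^{-2/\alpha},\qquad J:=\lceil\log_2(W/\varepsilon)\rceil,\qquad R:=2^{J+10},\qquad\tau_j:=\varepsilon\sqrt j.$$
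Let $\mathcal N$ be a maximal $1$-separated subset of $X$, and let $\mathcal N(x,r):=\mathcal N\cap B(x,r)$. For a pair $y\ne z$, define
$$v_{yz}:=\frac{\Delta\Phi}{\mu(s)},\qquad(w^0_{yz},w^1_{yz}):=\frac{\Delta F}{\nu(s)}\in\mathbb R^N\times\mathbb R^N.$$

For $x\in\mathcal N$, let $y$ range over $B(x,1)$ and let $z$ range over the points with $0<\|y-z\|\le W$. Let $V_x$ consist of $0$ and all the resulting vectors $\Phi(y)$ and $v_{yz}$. Let $U_x$ consist of $0$ and all the resulting vectors $w^0_{yz}$ and $w^1_{yz}$. Then $\operatorname{rad}(V_x)\le2$ and $\operatorname{rad}(U_x)\le1$.

The matrices that are accurate at $x$ form the closed set
$$\mathcal A_{x,0}:=\Big\{A:\ \big|\|Av\|-\|v\|\big|\le\varepsilon,\ \ |\langle Av,w\rangle|\le\varepsilon\ \text{ for all }v\in V_x,\ w\in U_x\Big\}.$$
For $j\ge1$, define closed sets recursively by
$$\mathcal A_{x,j}:=\big\{A:\ \operatorname{dist}(A,\mathcal A_{y,j-1})\le\tau_j\ \text{ for all }y\in\mathcal N(x,2^j)\big\}.$$

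We measure distance to $\mathcal A_{x,J}$ in a seminorm adapted to the features near $x$. Put $\tilde V_x:=\bigcup_{y\in\mathcal N(x,2^{J+1})}V_y$ and $\|E\|_x:=\max_{v\in\tilde V_x}\|Ev\|$, and let
$$p_x(A):=\inf_{A=H+E}\Big(\|H\|+\sqrt{J+1}\,\|E\|_x\Big),\qquad\varphi_x(A):=\inf_{A'\in\mathcal A_{x,J}}p_x(A-A').$$
Call $x\in\mathcal N$ a *defect* of $A$ if $\varphi_x(A)\ge\tau_{J+1}$. Call $y\in X$ *regular* for $A$ if $B(y,R)$ contains no defect of $A$.

The first lemma corrects a matrix away from its defects.

**Lemma III.2 (Correction).** *Suppose that a nonempty set $Y\subseteq\mathcal N$ contains no defect of $A$. Then there are matrices $(\Gamma_y)_{y\in X}$ with the following properties.*

*(i) If $y$ and $z$ are within distance $1$ of $Y$, then $\|\Gamma_y-\Gamma_z\|\le C\varepsilon\mu(s)$.*

*(ii) If $x\in Y$, $y\in B(x,1)$, $v\in V_x$ and $w\in U_x$, then*
$$\big|\|\Gamma_yv\|^2-\|v\|^2\big|\le C\varepsilon,\qquad|\langle\Gamma_yv,w\rangle|\le C\varepsilon.$$

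The second lemma assigns a suitable matrix to every location. A *labelling* of $D\subseteq X$ gives each $y\in D$ a color in $\{0,1\}$ and a matrix for which $y$ is regular. We require that two points of the same color at distance at most $R$ receive the same matrix.

**Lemma III.3 (Two colors).** *If $C_0$ is large enough, then $X$ has a labelling.*

### D. Gluing

*Proof of Proposition III.1.* Take a labelling of $X$, and call the set of all points with a given color and matrix a *piece*. Distinct pieces of the same color are more than $R$ apart. Their neighborhoods $P^+:=\{y:\operatorname{dist}(y,P)\le R/3\}$ are therefore disjoint.

For each piece $P$, apply Lemma III.2 to its matrix and to $Y=\{x\in\mathcal N:\operatorname{dist}(x,P)\le R\}$. Call the resulting matrices $\Gamma^P_y$. For $a\in\{0,1\}$, define $g_a(y):=\Gamma_y^P\Phi(y)$ if $y\in P^+$ for a piece $P$ of color $a$, and $g_a(y):=0$ otherwise. By (ii), $\|g_a(y)\|\le C$.

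Let $X_0$ be the set of points of color $0$. With $\operatorname{dist}(y,\emptyset)=\infty$, set
$$\theta(y):=\frac\pi2\min\Big(1,\frac{4\operatorname{dist}(y,X_0)}R\Big),\qquad\chi_0:=\cos\theta,\qquad\chi_1:=\sin\theta.$$
Each $\chi_a$ is $(2\pi/R)$-Lipschitz, and $\chi_0^2+\chi_1^2=1$. If $\chi_a(y)\ne0$, then $y$ is within $R/4$ of a piece of color $a$. Define
$$f:=(\chi_0g_0,\ \chi_1g_1).$$
Then $\|f(y)\|\le C$. If $s>W$, then $\mu(s)\ge1/\varepsilon$ and $\|\Delta F\|\le\nu(s)$, so this bound alone gives (7)–(9).

Now let $s\le W$, and choose $x\in\mathcal N$ with $y\in B(x,1)$. We have
$$\Delta(\chi_ag_a)=\chi_a(y)\,\Delta g_a+(\Delta\chi_a)\,g_a(z).$$
The last term has norm at most $Cs/R\le C\varepsilon\mu(s)$, because $s/\mu(s)\le W\le\varepsilon R$. If $\chi_a(y)\neq0$, then $y,z\in P_a^+$ for a single piece $P_a$ of color $a$, because $R/4+W\le R/3$. In that case
$$\Delta g_a=\mu(s)\,\Gamma_y^{P_a}v_{yz}+(\Gamma_y^{P_a}-\Gamma_z^{P_a})\Phi(z),$$
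and (i) bounds the last term by $C\varepsilon\mu(s)$. Consequently,
$$\frac{\Delta f}{\mu(s)}=\Big(\chi_0(y)\Gamma_y^{P_0}v_{yz},\ \ \chi_1(y)\Gamma_y^{P_1}v_{yz}\Big)+e,\qquad\|e\|\le C\varepsilon,$$
where a block with $\chi_a(y)=0$ is read as zero.

By (ii), the squared norm of the right side is within $C\varepsilon$ of $\|v_{yz}\|^2$. Its inner product with $(w^0_{yz},w^1_{yz})$ is at most $C\varepsilon$ in absolute value. These two facts are (8) and (9). They also give $\|\Delta f\|\le C\mu(s)$, which together with $\|f\|\le C$ proves (7). ∎

## References

[1] W. B. Johnson and J. Lindenstrauss, "Extensions of Lipschitz mappings into a Hilbert space," *Contemp. Math.*, vol. 26, 1984.

[2] K. G. Larsen and J. Nelson, "Optimality of the Johnson–Lindenstrauss lemma," *Proc. FOCS*, 2017.

[3] N. Alon and B. Klartag, "Optimal compression of approximate inner products and dimension reduction," *Proc. FOCS*, 2017; arXiv:1610.00239.

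[4] U. Lang and C. Plaut, "Bilipschitz embeddings of metric spaces into space forms," *Geom. Dedicata*, vol. 87, 2001.

[5] A. Gupta, R. Krauthgamer and J. R. Lee, "Bounded geometries, fractals, and low-distortion embeddings," *Proc. FOCS*, 2003.

[6] OpenAI, "A doubling Hilbert subset with no finite-dimensional bi-Lipschitz embedding," preprint, github.com/openai/math, 2026.

[7] P. Indyk and A. Naor, "Nearest-neighbor-preserving embeddings," *ACM Trans. Algorithms*, vol. 3, 2007.

[8] P. Assouad, "Plongements lipschitziens dans $\mathbb R^n$," *Bull. Soc. Math. France*, vol. 111, 1983.

[9] A. Naor and O. Neiman, "Assouad's theorem with dimension independent of the snowflaking," *Rev. Mat. Iberoam.*, vol. 28, 2012.

[10] A. Naor and K. Ren, "A threshold phenomenon for embeddings of Euclidean snowflakes and impossibility of dimension reduction," arXiv:2609.01079.

[11] "Improved Assouad embeddings for doubling subsets of Hilbert space," arXiv:2612.44237.

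[12] J.-P. Kahane, "Hélices et quasi-hélices," in *Mathematical Analysis and Applications, Part B*, Academic Press, 1981.

[13] M. Talagrand, "Approximating a helix in finitely many dimensions," *Ann. Inst. H. Poincaré Probab. Statist.*, vol. 28, 1992.

[14] L.-A. Gottlieb and R. Krauthgamer, "A nonlinear approach to dimension reduction," *Proc. SODA*, 2011; arXiv:0907.5477.

[15] Y. Bartal, B. Recht and L. J. Schulman, "Dimensionality reduction: beyond the Johnson–Lindenstrauss bound," *Proc. SODA*, 2011.

[16] Y. Gordon, "On Milman's inequality and random subspaces which escape through a mesh in $\mathbb R^n$," in *Geometric Aspects of Functional Analysis*, Springer, 1988.

[17] P. Gács, "Reliable cellular automata with self-organization," *J. Stat. Phys.*, vol. 103, 2001.

[18] B. Durand, A. Romashchenko and A. Shen, "Fixed-point tile sets and their applications," *J. Comput. System Sci.*, vol. 78, 2012.

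[19] I. J. Schoenberg, "Metric spaces and positive definite functions," *Trans. Amer. Math. Soc.*, vol. 44, 1938.

[20] C. Liaw, A. Mehrabian, Y. Plan and R. Vershynin, "A simple tool for bounding the deviation of random matrices on geometric sets," in *Geometric Aspects of Functional Analysis*, Springer, 2017.

[21] R. Vershynin, *High-Dimensional Probability*, 1st ed., Cambridge University Press, 2018.

[22] M. Ledoux, *The Concentration of Measure Phenomenon*, AMS, 2001.

[23] J. R. Lee and A. Naor, "Extending Lipschitz functions via random metric partitions," *Invent. Math.*, vol. 160, 2005.

[24] M. D. Kirszbraun, "Über die zusammenziehende und Lipschitzsche Transformationen," *Fund. Math.*, vol. 22, 1934.

[25] G. Bell and A. Dranishnikov, "On asymptotic dimension of groups," *Algebr. Geom. Topol.*, vol. 1, 2001.

## Appendix

Sections A–D prove Lemmas III.2 and III.3 in the notation of Section III-C. Section E proves Theorem II.2.

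### A. Preliminaries

**Lemma A.1.** *If $C_0$ is large enough, then $\mathbb P(G\in\mathcal A_{x,j})\ge1/2$ for all $x\in\mathcal N$ and $j\ge0$.*

*Proof.* We first bound the widths of $V_x$ and $U_x$. Let $\vartheta:=\min(1-\beta,\alpha/4)$, and note that $1-\beta=\beta-\alpha$. By (5) and the hypothesis on $F$, the vectors $v_{yz}$ and $w^a_{yz}$ have norm at most $2\min(s,1/s)^\vartheta$.

Given $\eta\in(0,1]$, set $\zeta:=(\eta/2)^{1/\vartheta}$. Pairs with $s\notin[\zeta,1/\zeta]$ give vectors within $\eta$ of $0$. The remaining pairs lie in $B(x,2/\zeta)$, and their increments $\Delta\Phi,\Delta F$ have norm at most $2/\zeta$.

Both $\Phi$ and $F$ are $\beta$-Hölder with constant $2$. On $[\zeta,\infty)$, the functions $1/\mu$ and $1/\nu$ are bounded by $1/\zeta$ and are $(2/\zeta^2)$-Lipschitz. So if the endpoints of two remaining pairs differ by at most $\delta\le1$, their vectors differ by at most
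$$4\delta^\beta/\zeta+8\delta/\zeta^3\le12\delta^\beta/\zeta^3.$$
Choose $\delta$ to make the right side equal to $\eta$. By (4), $B(x,2/\zeta)$ splits into at most $(16/(\zeta\delta))^d$ cells of diameter at most $\delta$. The vectors $\Phi(y)$ also vary by at most $\eta$ on each cell.

It follows that $V_x$ and $U_x$ are each covered by $(2/\eta)^{Cd}$ balls of radius $\eta$. Dudley's entropy bound [21, Ch. 8] gives
$$\omega(V_x)+\omega(U_x)\le C\int_0^1\sqrt{d\log(2/\eta)}\,d\eta\le C\sqrt d.$$
For large $C_0$, the expectations in (10) and (11) are thus at most $\varepsilon/4$. Markov's inequality proves the case $j=0$.

For $j\ge1$, induction together with (4) and (12) gives
$$\mathbb P(G\notin\mathcal A_{x,j})\le2^{(j+2)d}e^{-N\tau_j^2/2}\le2^{(j+2)d}e^{-C_0dj/2}\le1/2.\qquad∎$$

### B. Deterministic Analysis: Proof of Lemma III.2

Let $t:=\sum_{j=1}^{J+1}\tau_j$. Since $J\le C\log(1/\varepsilon)$,
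$$t^2\le\varepsilon^2(J+1)^3\le C\varepsilon.\tag{13}$$
The corrections at points of $Y$ will have norm at most $t$, so their quadratic contribution is negligible.

*1) Linearizing the constraints:* For $x\in\mathcal N$, let $\mathcal C_{x,0}$ be the set of matrices $\Gamma$ such that, for all $v\in V_x$ and $w\in U_x$,
$$\Big|\|\Gamma v\|^2-\|(\Gamma-A)v\|^2-\|v\|^2\Big|\le10\varepsilon+4t^2,\qquad|\langle\Gamma v,w\rangle|\le2\varepsilon.\tag{14}$$
Both expressions inside the absolute values are affine in $\Gamma$. For $j\ge1$ and $r\ge0$, define
$$\mathcal C_{x,j}(r):=\big\{\Gamma:\operatorname{dist}(\Gamma,\mathcal C_{y,j-1})\le\tau_j\ \text{ for all }y\in\mathcal N(x,r)\big\},\qquad\mathcal C_{x,j}:=\mathcal C_{x,j}(2^j).$$
These sets are closed and convex, possibly empty, and they decrease with $r$.

We claim that, for $0\le j\le J$, we have $A'+E\in\mathcal C_{x,j}$ whenever

- $A'\in\mathcal A_{x,j}$,
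- $\|Ev\|\le\varepsilon$ for all $v\in V_y$ and $y\in\mathcal N(x,2^{j+1})$, and
- $\|A'+E-A\|\le t-\sum_{i=1}^j\tau_i$.

For $j=0$, the matrix $\Gamma=A'+E$ satisfies $|\|\Gamma v\|-\|v\||\le2\varepsilon$, $|\langle\Gamma v,w\rangle|\le2\varepsilon$ and $\|(\Gamma-A)v\|\le2t$. These bounds imply (14).

For $j\ge1$ and $y\in\mathcal N(x,2^j)$, choose $A''\in\mathcal A_{y,j-1}$ within $\tau_j$ of $A'$. Since $\mathcal N(y,2^j)\subseteq\mathcal N(x,2^{j+1})$, the pair $A'',E$ satisfies the three conditions at $(y,j-1)$. By induction $A''+E\in\mathcal C_{y,j-1}$, and the claim follows.

A point $x\in Y$ is not a defect. Hence $A=A'+H+E$ with $A'\in\mathcal A_{x,J}$, $\|H\|\le\tau_{J+1}$ and $\|E\|_x\le\varepsilon$. The claim with $j=J$ yields
$$\operatorname{dist}(A,\mathcal C_{x,J})\le\tau_{J+1}\qquad(x\in Y).\tag{15}$$

*2) Averaging projections:* We obtain continuity by averaging over a radius, as is done for random partitions in Lipschitz extension [23]. For $x\in Y$, set $\Gamma_x^{J+1}:=A$. For $j=J,\dots,1$, set
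$$\Gamma_x^j:=2^{-j}\int_0^{2^j}\Pi_{\mathcal C_{x,j}(r)}\big(\Gamma_x^{j+1}\big)\,dr,$$
where $\Pi$ denotes nearest-point projection. The integrand is piecewise constant, since $\mathcal N$ is finite.

The recursion maintains
$$\operatorname{dist}(\Gamma_x^{j+1},\mathcal C_{x,j})\le\tau_{j+1}.\tag{16}$$
For $j=J$ this is (15). Given (16), every set in the integral is nonempty, and every projection moves $\Gamma^{j+1}_x$ by at most $\tau_{j+1}$. All the projections lie in the convex set $\mathcal C_{x,j}(0)$, and so does their average. This is (16) for $j-1$. At the end of the recursion,
$$\operatorname{dist}(\Gamma_x^1,\mathcal C_{x,0})\le\varepsilon,\qquad\|\Gamma_x^1-A\|\le t-\varepsilon.\tag{17}$$

*3) Comparing two locations:* Let $x,x'\in Y$ and $\delta:=\|x-x'\|$. Fix $j$, and abbreviate $\rho:=2^j$, $\tau:=\tau_{j+1}$, $M:=\Gamma_x^{j+1}$ and $M':=\Gamma_{x'}^{j+1}$. We show that
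$$\|\Gamma_x^j-\Gamma_{x'}^j\|\le\|M-M'\|+6\tau\min\big(1,\sqrt{\delta/\rho}\big).\tag{18}$$

Write $\Pi_r$ and $\Pi'_r$ for the projections onto $\mathcal C_{x,j}(r)$ and $\mathcal C_{x',j}(r)$. For every $r\in[0,\rho]$, (16) gives
$$\|\Pi_rM-\Pi_r'M'\|\le\|M-M'\|+2\tau.\tag{19}$$
This proves (18) when $\delta\ge\rho/2$, so assume $\delta<\rho/2$.

The function $h(r):=\operatorname{dist}(M,\mathcal C_{x,j}(r))^2$ is nondecreasing on $[0,\rho]$ and takes values in $[0,\tau^2]$. For nonempty closed convex sets $\mathcal C'\subseteq\mathcal C$, the optimality condition for projection onto $\mathcal C$ implies
$$\|\Pi_{\mathcal C'}M-\Pi_{\mathcal C}M\|^2\le\operatorname{dist}(M,\mathcal C')^2-\operatorname{dist}(M,\mathcal C)^2.$$
For $r\in[\delta,\rho-\delta]$, both $\mathcal C_{x,j}(r)$ and $\mathcal C_{x',j}(r)$ contain $\mathcal C_{x,j}(r+\delta)$ and are contained in $\mathcal C_{x,j}(r-\delta)$. Compare both $\Pi_rM$ and $\Pi'_rM$ with $\Pi_{r-\delta}M$, and use that $\Pi'_r$ is $1$-Lipschitz. This gives
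$$\|\Pi_rM-\Pi'_rM'\|\le\|M-M'\|+2\sqrt{h(r+\delta)-h(r-\delta)}.\tag{20}$$
Moreover,
$$\int_\delta^{\rho-\delta}\big(h(r+\delta)-h(r-\delta)\big)\,dr\le2\delta\tau^2.$$

Average over $r$, using (20) and the Cauchy–Schwarz inequality on $[\delta,\rho-\delta]$, and (19) elsewhere. The excess over $\|M-M'\|$ is at most
$$2\tau\sqrt{2\delta/\rho}+4\tau\delta/\rho\le6\tau\sqrt{\delta/\rho},$$
which proves (18).

Since $\gamma\le1/2$, we have $\min(1,\sqrt u)\le u^\gamma$ for all $u\ge0$. Summing (18) over $j$ therefore gives
$$\|\Gamma_x^1-\Gamma_{x'}^1\|\le6\varepsilon\delta^\gamma\sum_{j\ge1}\sqrt{j+1}\;2^{-\gamma j}\le C\varepsilon\delta^\gamma.\tag{21}$$
The series converges, so no power of $J$ remains in this bound.

*4) Extending from the net:* Distinct points of $Y$ are at distance at least $1$. By (21), $x\mapsto\Gamma^1_x$ is therefore $C\varepsilon$-Lipschitz. Kirszbraun's theorem [24] extends a Lipschitz map between subsets of Hilbert spaces without increasing its constant. Let $y\mapsto\Gamma_y$ be such an extension to $X$.

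For $s\le1$, property (i) follows from $s\le\mu(s)$. For $s\ge1$, pass to the nearest points of $Y$ and use (21). This gives the bound $C\varepsilon(2+(s+2)^\gamma)\le C\varepsilon\mu(s)$.

For (ii), use (17) to choose $\Gamma'\in\mathcal C_{x,0}$ with $\|\Gamma'-\Gamma_x^1\|\le\varepsilon$. Then $\|\Gamma'-A\|\le t$. By (13) and (14),
$$\big|\|\Gamma'v\|^2-\|v\|^2\big|\le10\varepsilon+8t^2\le C\varepsilon,\qquad|\langle\Gamma'v,w\rangle|\le2\varepsilon.$$
Since $\|\Gamma_y-\Gamma'\|\le C\varepsilon$ for $y\in B(x,1)$, property (ii) follows. ∎

### C. Probabilistic Analysis

Put $r_i:=1000^iR$ for $i\ge0$. A *sparse system of height $\ell$* is a sequence $\mathcal S=(S_0,\dots,S_{\ell-1})$, where each $S_i\subseteq X$ is $100r_i$-separated and may be empty. For $b>0$, write
$$\mathcal S[b]:=\bigcup_{i<\ell}\ \bigcup_{u\in S_i}B(u,br_i).$$

**Lemma A.2 (Sparse defects).** *Suppose $C_0$ is large enough. For every $z\in X$ and $\ell\ge0$, there are a matrix $A$ and a sparse system $\mathcal S$ of height $\ell$ such that every point of $B(z,9r_\ell)\setminus\mathcal S[2]$ is regular for $A$.*

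*Proof.* We use binary trees of defects as witnesses, as in [18].

*1) Counting trees:* A *$0$-tree* rooted at $x\in\mathcal N$ is the set $\{x\}$. An *$(i+1)$-tree* rooted at $x$ is the union of two $i$-trees rooted at $x$ and $x'$, where $r_i\le\|x-x'\|\le100r_i$.

An $i$-tree lies within $100\sum_{j<i}r_j\le r_i/8$ of its root. The two halves of an $(i+1)$-tree are therefore at least $3r_i/4$ apart. In particular, an $\ell$-tree has $2^\ell$ points. Seen from any one of them, the others form groups indexed by $i=0,\dots,\ell-1$, where group $i$ has $2^i$ points at distance at least $3r_i/4$.

Let $T_i$ be the largest number of $i$-trees with a given root. By (4), $T_{i+1}\le(400r_i)^dT_i^2$. Hence
$$\log T_\ell\le2^\ell d\sum_{i<\ell}2^{-i-1}\log(400r_i)\le C2^\ell d(J+1).$$
The ball $B(z,10r_\ell)$ contains at most $(40r_\ell)^d$ possible roots. So the number of $\ell$-trees rooted there is at most
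$$\exp\big(C2^\ell d(J+1)\big).\tag{22}$$

*2) Distant features are nearly orthogonal:* Suppose $\|x-x'\|\ge3r_i/4$, and take nonzero $v\in\tilde V_x$ and $v'\in\tilde V_{x'}$. The points defining $v$ lie within $2^{J+1}+1+W\le2^{J+2}$ of $x$, and similarly for $v'$. The points defining $v$ are thus at least $r_i/2$ from those defining $v'$.

Put $\sigma:=\min(s,1)$ if $v$ comes from a pair at distance $s$, and $\sigma:=1$ if $v=\Phi(y)$. Define $\sigma'$ in the same way. By (5), we have both
$$|\langle v,v'\rangle|\le4(\sigma\sigma')^{1-\beta}\qquad\text{and}\qquad|\langle v,v'\rangle|\le6(\sigma\sigma')^{-\beta}e^{-r_i^2/16}.$$
Their geometric mean with weights $\beta$ and $1-\beta$ gives
$$|\langle v,v'\rangle|\le6e^{-(1-\beta)r_i^2/16}.\tag{23}$$

*3) A tree of defects is unlikely:* Fix an $\ell$-tree $T$ and a matrix $H$. By the Hahn–Banach theorem, for each $x\in T$ there is a matrix $\Theta_x$ with
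$$\langle\Theta_x,H\rangle=p_x(H),\qquad\langle\Theta_x,\cdot\rangle\le p_x(\cdot)\le\min\big(\|\cdot\|,\sqrt{J+1}\,\|\cdot\|_x\big).$$
The second relation implies
$$\|\Theta_x\|\le1,\qquad\Theta_x\in\sqrt{J+1}\,\operatorname{conv}\{av^{\mathsf T}:\|a\|\le1,\ v\in\tilde V_x\}.$$
Using (23), the grouping from Step 1 and $J+1\le R$, we obtain
$$\Big\|\sum_{x\in T}\Theta_x\Big\|^2\le2^\ell\Big(1+6(J+1)\sum_{i\ge0}2^ie^{-(1-\beta)r_i^2/16}\Big)\le C2^\ell.$$
Therefore $\sum_{x\in T}p_x(H)\le C2^{\ell/2}\|H\|$ for every $H$. Since $|\varphi_x(A)-\varphi_x(A')|\le p_x(A-A')$, the function $\sum_{x\in T}\varphi_x$ is $C2^{\ell/2}$-Lipschitz.

By Lemma A.1 and (12),
$$\mathbb E\varphi_x(G)\le\mathbb E\operatorname{dist}(G,\mathcal A_{x,J})\le\sqrt{\pi/(2N)}\le\tau_{J+1}/2.$$
If every point of $T$ is a defect of $G$, then $\sum_{x\in T}\varphi_x(G)$ exceeds its mean by at least $2^\ell\tau_{J+1}/2$. By (12), this has probability at most
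$$\exp\big(-cN2^\ell\tau_{J+1}^2\big)\le\exp\big(-cC_02^\ell d(J+1)\big).\tag{24}$$
Choose $C_0$, depending only on $\alpha$, so that the product of (22) and (24) is less than one. Then some matrix $A$ has no $\ell$-tree of defects rooted in $B(z,10r_\ell)$.

*4) Forming the sparse system:* Let $Z$ be the set of defects of $A$ in $B(z,10r_\ell)$. Let $Z_i$ consist of the points that are roots of an $i$-tree contained in $Z$, but of no such $(i+1)$-tree. Then $Z=\bigcup_{i<\ell}Z_i$.

No two points of $Z_i$ have distance in $[r_i,100r_i]$, since their trees would combine into an $(i+1)$-tree. A maximal $r_i$-separated subset $S_i$ of $Z_i$ is therefore $100r_i$-separated. Finally, a point of $B(z,9r_\ell)$ that is not regular lies within $R$ of $Z$. It is thus within $R+r_i\le2r_i$ of some $S_i$, as required. ∎

### D. Proof of Lemma III.3

We first find boundaries that avoid two sparse systems at once. The construction is a form of the saturated union used in the theory of asymptotic dimension [25].

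**Lemma A.3 (Boundaries).** *Let $\mathcal S,\mathcal S'$ be sparse systems of height $\ell$, and let $z\in X$. There is a set $Q$ with $B(z,2r_\ell)\subseteq Q\subseteq B(z,3r_\ell)$ and the following property. If $y\in Q$, $y'\in X\setminus Q$ and $\|y-y'\|\le R$, then neither point belongs to $\mathcal S[4]\cup\mathcal S'[4]$.*

*Proof.* Call $B(u,5r_i)$, for $u\in S_i\cup S_i'$, a ball of *rank $i$*. Join two balls when they intersect, and identify each connected component with the union of its balls. We claim that, for $i\le\ell$, the components formed by the balls of rank less than $i$ have diameter at most $r_i$.

This is vacuous for $i=0$. Assume it for $i$, and add the balls of rank $i$. Call two of these *linked* if they intersect or meet a common old component. Linked balls have centers within $11r_i$ of each other.

If a new component contained three balls of rank $i$, then some ball of rank $i$ would be linked to two others. Their three centers would be pairwise within $22r_i$. Two of them come from the same system, which contradicts $100r_i$-separation. So a new component has at most two balls of rank $i$, and its diameter is at most $20r_i+3r_i\le r_{i+1}$. This proves the claim.

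Let $Q$ be the union of $B(z,2r_\ell)$ with all components that meet it. Then $Q\subseteq B(z,3r_\ell)$, and each ball of rank less than $\ell$ is either contained in $Q$ or disjoint from it. If $y$ or $y'$ belonged to $\mathcal S[4]\cup\mathcal S'[4]$, then both would lie in one such ball, because $R\le r_i$. This is impossible. ∎

*Proof of Lemma III.3.* We prove the following statement by induction on $\ell$.

> Let $D\subseteq X$, let $\mathcal S$ be a sparse system of height $\ell$, and suppose that every point of $D\setminus\mathcal S[2]$ is regular for $A$. Then $D$ has a labelling that equals $(0,A)$ on $D\setminus\mathcal S[4]$.

For $\ell=0$, the constant labelling works.

Now let $\mathcal S$ have height $\ell+1$, and put $\mathcal S^-:=(S_0,\dots,S_{\ell-1})$. For each $z\in S_\ell$, Lemma A.2 gives a matrix $A_z$ and a sparse system $\mathcal S^z$ of height $\ell$. Lemma A.3, applied to $\mathcal S^-$ and $\mathcal S^z$, gives a set $Q_z$. Distinct sets $Q_z$ are at least $94r_\ell>R$ apart.

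Put $D_0:=D\setminus\bigcup_zQ_z$. Since $Q_z\supseteq B(z,2r_\ell)$, every point of $D_0\setminus\mathcal S^-[2]$ is regular for $A$. By induction, $D_0$ has a labelling that equals $(0,A)$ outside $\mathcal S^-[4]$. By induction again, with the colors exchanged, each $D\cap Q_z$ has a labelling that equals $(1,A_z)$ outside $\mathcal S^z[4]$.

Combine these labellings. Consider two points at distance at most $R$ that lie in different parts. One lies in some $Q_z$ and the other in $D_0$. By Lemma A.3, their labels are $(1,A_z)$ and $(0,A)$, so their colors differ. The combination is therefore a labelling of $D$. It equals $(0,A)$ on $D\setminus\mathcal S[4]$, because this set is contained in $D_0\setminus\mathcal S^-[4]$. This completes the induction.

Finally, choose $z$ and $\ell$ with $X=B(z,9r_\ell)$. Apply Lemma A.2 and then the statement above with $D=X$. ∎

### E. Proof of Theorem II.2

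Let $b(n,q,\varepsilon)$ be the least number of bits that suffices to encode any $n$ points of the unit ball of $\mathbb R^q$ so that every squared distance can be recovered with additive error at most $\varepsilon$. For $n^{-0.49}\le\varepsilon\le0.1$ and $t:=\varepsilon^{-2}\log n$, Alon and Klartag [3, Thm. 1.1] prove
$$b(n,q,\varepsilon)=\begin{cases}\Theta(nt),&t\le q\le n,\\[2pt] \Theta\big(nq\log(2+t/q)\big),&\log n\le q\le t.\end{cases}\tag{25}$$

Take $n=K$ large, so that $t\le n$. Let $m$ be the least dimension in which (1) can be achieved for every set of at most $n$ points in the unit ball of $\mathbb R^n$. All these sets have doubling constant at most $K$, so it suffices to show $m\ge ct$. We may assume $m<t$.

After a translation, the image of such a set under $\Psi$ lies in the ball of radius $4$. Encoding the points $\Psi(y)/4$ determines $\|\Delta\Psi\|^2$ to within $16\varepsilon$. By (1), it determines $s^{2\alpha}$ to within $28\varepsilon$. The function $u\mapsto u^{1/\alpha}$ is $(4/\alpha)$-Lipschitz on $[0,4^\alpha]$, so the encoding determines $s^2$ to within $\varepsilon':=112\varepsilon/\alpha$.

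Take $\varepsilon_\alpha$ small enough that $\varepsilon'\le0.1$, and set $q:=\max(m,\lceil\log n\rceil)\le t$. We have shown that $b(n,n,\varepsilon')\le b(n,q,\varepsilon)$. By (25),
$$\frac qt\,\log\Big(2+\frac tq\Big)\ge c.$$
The left side tends to zero as $q/t\to0$, so $q\ge ct$. After decreasing $\varepsilon_\alpha$ if necessary, $ct>\lceil\log n\rceil$. Hence $m=q\ge c\,\varepsilon^{-2}\log K$. ∎
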